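# Complete Calabi–Yau Metrics from Non-Archimedean Potentials

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be the complement of a simple normal crossing anticanonical divisor in a Fano manifold. We prove that $X$ carries a complete Calabi–Yau metric whose potential grows at the rate of the Calabi ansatz if and only if the non-Archimedean Monge–Ampère equation on its Berkovich space has a homogeneous solution with that growth. Every such solution is the hybrid limit of the potential of a complete metric. No condition is imposed on the components of the divisor or on its dual complex. The criterion is equivalent to the existence of a critical point of a Mahler volume on the essential skeleton, and it is invariant under deformation of the pair.

## 1. Introduction

Let $\bar X$ be a smooth complex projective variety of dimension $n\ge2$. Let $D\in|-K_{\bar X}|$ be a reduced simple normal crossing divisor which is the support of an effective ample divisor $H$; this is automatic if $\bar X$ is Fano. We call $(\bar X,D)$ a *smooth log Calabi–Yau pair*. The affine variety $X=\bar X\setminus D$ has a holomorphic volume form $\Omega$ with simple poles along $D$, and a measure $\mu=\mathrm{const}\cdot(\sqrt{-1})^{n^2}\Omega\wedge\bar\Omega$. The Tian–Yau problem asks for a complete Kähler metric on $X$ with volume form $\mu$.

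Such a metric was found by Tian–Yau [TY90] when $\bar X$ is Fano and $D$ is smooth, and by Collins–Li [CL24] for two proportional components when $n\ge3$. Collins–Tong–Yau [CTY24] solved the model equation for fewer than $n$ proportional components. Recently J. Li and Y. Liu [LL26] constructed complete metrics for fewer than $n$ ample components. They also showed that none exists for two ample curves on a surface. So the problem is to find the condition on $(\bar X,D)$ that decides existence.

Wang [Wan25] suggested looking for it on the Berkovich analytification $X^{\rm na}$ over the trivially valued field $\mathbf C$. Let $\mu^{\rm na}$ be the Lebesgue measure on the essential skeleton $\mathrm{Sk}\subset X^{\rm na}$. A *non-Archimedean Calabi–Yau potential* is a continuous plurisubharmonic function $u$, in the sense of §2.1, with
$$\mathrm{MA}(u)=\mu^{\rm na}.$$
Wang built one from the solution of [CTY24], and identified it with the limit of the Tian–Yau and Collins–Li potentials. We show that this equation governs the existence of complete metrics for every smooth log Calabi–Yau pair.

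Put $d=\dim\mathrm{Sk}$ and $\alpha=(n+d)/n$. Let $\rho=-\log|s_H|$, defined on $X$ by a positively curved metric and on $X^{\rm na}$ by the trivial metric. A function on $X$, $X^{\rm na}$ or $\mathrm{Sk}$ has *Calabi growth* if it lies between $C^{-1}\rho^\alpha-C$ and $C\rho^\alpha+C$. We call $u$ *homogeneous* if it has Calabi growth and $u(sv)=s^\alpha u(v)$ for $s>0$.

**Theorem A.** *Let $u$ be a homogeneous non-Archimedean Calabi–Yau potential. There is a smooth strictly plurisubharmonic function $\Phi$ on $X$, of Calabi growth, such that:*

1. *$(dd^c\Phi)^n=\mu$, and the metric $dd^c\Phi$ is complete;*
2. *$T^{-\alpha}\Phi$ converges to $u$ on the hybrid space as $T\to\infty$;*
3. *geodesic balls of large radius $R$ about a fixed point have volume comparable to $R^{2nd/(n+d)}$.*

The proof gives $\Phi=\tilde g^{\alpha}+O(\tilde g^{\alpha-\delta})$ at infinity for some $\delta>0$, where $\tilde g$ is an extremal function on $X$ defined explicitly by $u$.

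To state the converse, let $g$ be a continuous function on $\mathrm{Sk}$, homogeneous of degree one and positive away from the origin. Define
$$\mathrm{vol}(g)=\lim_{m\to\infty}\frac{n!}{m^n}\dim\{f\in\mathcal O(X):\log|f|\le mg\text{ on }\mathrm{Sk}\},$$
$$\mathcal M(g)=\mu^{\rm na}\{g\le1\}^{1/d}\,\mathrm{vol}(g)^{1/n}.$$
For a torus, $\mathcal M^n$ is a constant times the product of the volumes of a body and its polar. We therefore call $\mathcal M$ the *Mahler volume*.

**Theorem B.** *For a smooth log Calabi–Yau pair, the following are equivalent.*

1. *There is a complete Kähler metric $dd^c\Phi$ on $X$ with $(dd^c\Phi)^n=\mu$ and $\Phi$ of Calabi growth.*
2. *There is a non-Archimedean Calabi–Yau potential of Calabi growth.*
3. *There is a homogeneous non-Archimedean Calabi–Yau potential.*
4. *The Mahler volume $\mathcal M$ has a critical point.*

**Corollary C.** *Consider a log smooth projective family of smooth log Calabi–Yau pairs over a smooth connected base, with $H$ relatively ample. If one fiber has a metric as in Theorem B(1), then every fiber does.*

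In §7 we apply the criterion to Fano pairs in which no component of $D$ is ample.

We now describe the proof and its relation to earlier work. The potential $u$ is only continuous, so there is no ansatz to differentiate. We instead solve Yau's equation on $\bar X$ at each large scale $T$, and show that the solution is within $T^{-\gamma}$ of a lift of $u$. Hybrid convergence of potentials was studied for compact degenerations by Y. Li [Li25]. The polynomial rate is essential here. We derive it from invariance of log plurigenera and the arithmetic Nullstellensatz.

Next we construct the linearization of the equation at $u$ as a limit of Green operators. This requires no regularity of $u$. Finitely many harmonic modes grow in relative size as one passes to smaller scales, and we cancel them by changing the volume form near infinity. That device, a degree argument for it, and a gradient bound for $\sqrt\Phi$ appear in [LL26] for ample components, as does a weighted volume product. J. Liu [Liu26] uses compactified equations and harmonic corrections in the case of Euclidean volume growth.

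For the converse we rewrite the equation as an optimal transport problem, following [Li26] and using the bases of Blum–Liu [BL26]. We then extend the monotonicity formula of Collins–Tong [CT25] to this setting.

### Organization

Sections 2 and 3 collect the pluripotential theory that we use. Section 4 proves the effective comparison between the two geometries. Theorem A is proved in §5 in five steps, and Theorem B and Corollary C in §6. Section 7 contains examples and remarks.

### Notation

- We write psh for plurisubharmonic, NA for non-Archimedean, and SNC for simple normal crossing.
- We set $dd^c=\frac{\sqrt{-1}}{\pi}\partial\bar\partial$, and $\log|f|(v)=-v(f)$ on $X^{\rm na}$.
- The letters $C,c,\gamma$ denote positive constants, independent of $T$ and $m$, which may change from line to line.
- The Laplacian $\Delta_\phi$ is the trace of $dd^c$ with respect to $dd^c\phi$. Thus $\Delta_\phi\phi=n$.

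## 2. Interlude I: Potentials on the Berkovich space

### 2.1. Setup

We replace $H$ by a multiple when convenient. We may assume that $R_m=H^0(\bar X,mH)\subset\mathcal O(X)$ is spanned by monomials of degree $m$ in $R_1$. Put $V=(H^n)$.

The skeleton is the cone over the dual complex of $D$. Its maximal cones $\sigma$ correspond to the minimal strata $Z_\sigma$. These all have codimension $d$, and the residues of $\Omega$ on them have equal mass [Kol13, §4.4]. There is a continuous retraction $p:X^{\rm na}\to\mathrm{Sk}$ with $\rho\circ p=\rho$ and $\log|f|\le\log|f|\circ p$ for $f\in\mathcal O(X)$ [JM12].

An *elementary function* is $\ell=a\log|f|+\lambda$, with $f\in\mathcal O(X)\setminus0$, $a\in\mathbf Q_{>0}$ and $\lambda\in\mathbf R$. By a *continuous psh function* on $X^{\rm na}$ we mean a locally uniform limit of real-valued finite maxima of elementary functions. The operator $\mathrm{MA}$ of [CLD25] is defined on these. It is local, and continuous under locally uniform limits. We write $\mathrm{CPSH}(H)$ for the continuous psh metrics on $H$, regarded as functions $\rho+O(1)$ on $X^{\rm na}$.

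Fix a point $p_\sigma\in Z_\sigma$ and algebraic local coordinates $(z_1,\dots,z_d,y_1,\dots,y_{n-d})$ at it, with the $z_i$ defining the components of $D$. Expand
$$f=\sum c_{\sigma,\beta,\beta'}(f)\,z^\beta y^{\beta'}.$$
At $t\in\sigma=\mathbf R^d_{\ge0}$, the value of $\log|f|$ is the maximum of $-\langle\beta,t\rangle$ over the nonzero terms.

**Lemma 2.1.** *For $0\ne f\in R_m$ and $t$ interior to $\sigma$, this maximum is attained by a term with $|\beta|+|\beta'|\le C_1m$. Hence the members of $\mathrm{CPSH}(lH)$ are $Cl$-Lipschitz on $\mathrm{Sk}$.*

*Proof.* Order the exponents by $\langle\beta,t\rangle$ and then lexicographically. The least exponent defines a valuation $\mathbf v$ with values in $\mathbf Z^n$. By Bézout's theorem, the irreducible relation $\sum a_k(z,y)f^k=0$ has degree at most $Cm$ in each coordinate $z_i,y_j$. Two of its terms have the same valuation. So $(k'-k)\mathbf v(f)=\mathbf v(a_k)-\mathbf v(a_{k'})$ for some $k\neq k'$, and $|\mathbf v(f)|\le C_1m$. ∎

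### 2.2. Global results

Let $E$ be the Monge–Ampère energy on $\mathrm{CPSH}(H)$, with $E(\rho)=0$ and $E'=\mathrm{MA}$. We use the following results of [BJ22]; for the last one see also [BE21].

**(N1)** Let $\nu$ be a measure of mass $V$ with compact support in $\mathrm{Sk}$. Then $\mathrm{MA}(\psi)=\nu$ has a solution in $\mathrm{CPSH}(H)$, unique up to a constant. It maximizes $\mathcal F(\psi)=E(\psi)-\int\psi\,d\nu$. If $\psi'\in\mathrm{CPSH}(H)$ and $\psi'\le\psi$ on $\operatorname{supp}\nu$, then $\psi'\le\psi$ everywhere.

**(N2)** In this situation, if $\mathcal F(\psi')\ge\mathcal F(\psi)-\varepsilon$ with $\varepsilon\le1$, then $\psi'-\psi$ has oscillation at most $C\varepsilon^\gamma$ on any fixed compact subset of $\mathrm{Sk}$. This is the Hölder estimate for integration against measures of bounded energy. It applies to the Dirac masses in question by Lemma 2.1.

**(N3)** Let $h$ be continuous on $X^{\rm na}$, with $h-\rho$ either constant near infinity or tending to $+\infty$. Its psh envelope belongs to $\mathrm{CPSH}(H)$. The Monge–Ampère measure of the envelope is supported on the contact set, and is the derivative of the energy of the envelope with respect to $h$.

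**(N4)** We have $E(\psi)=\lim n!\,m^{-n}\sum_j\lambda_j$, where the $\lambda_j$ are the jumps of the filtration $\{f\in R_m:m^{-1}\log|f|+\lambda\le\psi\}$.

For a function $\tau$ on $\mathrm{Sk}$, let $P_H\tau$ be the envelope of $\tau\circ p$. It is the largest psh metric that is at most $\tau$ on $\mathrm{Sk}$. Raising the obstacle off $\mathrm{Sk}$ does not change it, so by (N3) its measure is supported on $\mathrm{Sk}$. Let $P\tau$ be the supremum of all elementary functions that are at most $\tau$ on $\mathrm{Sk}$.

**Lemma 2.2.** *Let $\tau$ be continuous with Calabi growth, and fix $r\ge1$ and $C_0$. For $l$ and $R$ large in terms of $r$, $C_0$ and the growth constants, the following hold.*

(a) *Suppose $\ell=a\log|f|+\lambda$ is at most $\tau$ on $\mathrm{Sk}\cap\{\rho\le R\}$, and $\ell(v)\ge-C_0$ at a point with $\rho(v)\le r$. Then $a\log|f|\le l\rho$, and $\ell\le\tau$ on all of $\mathrm{Sk}$.*

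(b) *$P\tau=P_{lH}\tau$ on $\{\rho\le r\}$. In particular $P\tau$ is continuous psh, with Calabi growth.*

(c) *If $\tau=u|_{\rm Sk}$ for an NA Calabi–Yau potential $u$ of Calabi growth, then $u=P\tau$ and $\mathrm{MA}(P_{lH}\tau)\le\mu^{\rm na}$.*

*Proof.* We have $\lambda=2\ell(v)-\ell(2v)\ge-C(r)$ and $\lambda\le\tau(0)$. Thus $a\log|f|\le C(r)$ on $\{\rho\le1\}$, and $\ell\le C(r)\rho+\tau(0)$ everywhere. As $\alpha>1$, this proves (a). Part (b) follows; for the lower growth bound, use tangent lines of $C^{-1}\rho^\alpha-C$.

For (c), let $\psi$ be the envelope of $u$ in $\mathrm{CPSH}(lH)$. The function $\max(\psi+\varepsilon,u)$ equals $\psi+\varepsilon$ near the contact set. Letting $\varepsilon\to0$ gives $\mathrm{MA}(\psi)\le\mathrm{MA}(u)=\mu^{\rm na}$. By (N1), $\psi=P_{lH}\tau$, so $P\tau\le u$. The reverse inequality follows by applying (a) to the elementary functions that approximate $u$ from below on $\{\rho\le R\}$. ∎

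## 3. Interlude II: Pluripotential theory at scale $T$

Let $\omega_0=dd^c\rho$, a Kähler form on $\bar X$. For large $T$ put
$$\rho_T=\rho/T,\qquad \mu_T=T^{-d}\mu,\qquad \mathrm{MA}_T(\phi)=T^n(dd^c\phi)^n.$$
Then $(dd^c\Phi)^n=\mu$ is equivalent to $\mathrm{MA}_T(T^{-\alpha}\Phi)=\mu_T$.

Let $\mathcal L_T$ be the set of psh functions $\phi$ on $X$ with $\phi-\rho_T$ bounded. Let $E_T$ be the primitive of $\mathrm{MA}_T$ on $\mathcal L_T$ that vanishes at $\rho_T$. A member of $\mathcal L_T$ is called smooth if $\phi-\rho_T$ is smooth on $\bar X$.

A net $(x,T)$ with $T\to\infty$ converges to $v\in X^{\rm na}$ in the hybrid space if $T^{-1}\log|f(x)|\to\log|f|(v)$ for all $f\in\mathcal O(X)$. We normalize $\mu$ so that $\mu_T\to\mu^{\rm na}$ there [Shi22].

Fix a large constant $A$. A psh function that is uniformly bounded on $\{\rho_T\le2A\}$ can be glued to a multiple of $\rho_T-3A/2$ by taking a maximum. So the mixed $\mathrm{MA}_T$-masses of such functions on $\{\rho_T\le A\}$ are bounded independently of $T$. We call this the *Chern–Levine–Nirenberg (CLN) bound*.

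### 3.1. Boxes

Put $t_i=-\log|s_{D_i}|$ for smooth metrics on the $\mathcal O(D_i)$. For $k\in\mathbf Z^d$ with all entries above a fixed large constant, let $\Pi_{\sigma,k}$ be the set $\{k_i\le t_i<k_i+1\}$ near $Z_\sigma$. Its $\mu$-measure is $1+O(e^{-\min k_i})$. These boxes cover $\{\rho_T\le A\}$ up to $\mu_T$-measure $O(1/T)$.

We match $\Pi_{\sigma,k}$ with the cube $k/T+[0,1/T)^d$ in $\sigma$. Let $S_T$ be the finite set of points $k/T$ whose boxes meet $\{\rho_T\le A\}$. For a function $\xi$ on $\mathrm{Sk}$, its *lift* $[\xi]_T$ equals the average of $\xi$ over the matching cube on each box, and is zero off the boxes.

Enlarge each box by a fixed amount to a set $\Pi^+_{\sigma,k}$ containing a neighborhood, of fixed size in logarithmic coordinates, of the torus
$$\mathbf T_{\sigma,k}=\{|z_i|=e^{-k_i},\ |y_j|=r_0\}.$$
Here $r_0$ is small and fixed. For $\phi$ on $X$, put $\phi^\flat(k/T)=\sup_{\Pi^+_{\sigma,k}}\phi$. We also regard $\phi^\flat$ as constant on each cube.

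**Lemma 3.1.** *If $\phi$ is psh and $|\phi|\le C$ on $\{\rho_T\le2A\}$, then*
$$\int_{\rho_T\le A}|\phi-[\phi^\flat]_T|\,d\mu_T\le CT^{-1/2}.$$

*Proof.* For large $C$, the form $\eta=C\omega_0+T^{-1}dd^c\sum t_i^2$ is comparable to $\omega_0+T^{-1}\sum dt_i\wedge d^ct_i$ on this region. It satisfies $\eta^n\ge c\mu_T$ on the boxes, and $\eta/T$ has a bounded potential. The CLN bound gives $\int|d\phi|_\eta^2\,\eta^n\le C/T$. Hence $\int|d\phi|^2d\mu_T\le C/T$ over the boxes, for the larger metric $\omega_0+\sum dt_i\wedge d^ct_i$. The enlarged boxes are connected and have uniform geometry in this metric. Apply the Poincaré and submean inequalities on each of them, and sum. ∎

### 3.2. Uniform estimates

Put $\bar\mu_T=\mathbf 1_{\{\rho_T\le A\}}\mu_T+T^{-1}\omega_0^n$.

**Lemma 3.2.** *Let $\lambda\le C\bar\mu_T$ be a smooth positive volume form on $O$, where $O=\bar X$ or $O\Subset X$ is open.*

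(a) *If $O=\bar X$ and $\phi\in\mathcal L_T$ solves $\mathrm{MA}_T(\phi)=\lambda$, then $\operatorname{osc}(\phi-\rho_T)\le C$.*

(b) *If $B\subset O$ is compact and $\lambda(B)\le\varepsilon$, there is a smooth $\chi\in\mathcal L_T$ with $|\chi-\rho_T|\le C$ and $\mathrm{MA}_T(\chi)\ge c\varepsilon^{-1/2}\lambda$ on $B$. In particular $\Delta_\phi\chi\ge c\varepsilon^{-1/2n}$ on $B$ whenever $\mathrm{MA}_T(\phi)=\lambda$.*

(c) *Let $\phi$ be a smooth psh solution of $\mathrm{MA}_T(\phi)=\lambda$, belonging to $\mathcal L_T$ if $O=\bar X$. Let $U\in\mathcal L_T$ satisfy $|U-\rho_T|\le C$, and $U\le\phi$ near $\partial O$. If $\int(U-\phi)_+\lambda\le\varepsilon$ with $\varepsilon$ small, then $U\le\phi+C\varepsilon^\gamma$ on $O$.*

*Proof.* We have $\bar\mu_T\le e^{CT}\omega_0^n$. For $\phi\in\mathcal L_T$ with $\sup(\phi-\rho_T)=0$, Skoda's inequality on $(\bar X,\omega_0)$ therefore gives
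$$\bar\mu_T\{\phi-\rho_T<-s\}\le Ce^{(C-cs)T}.$$
So $\int e^{\rho_T-\phi}d\bar\mu_T\le C$. Kołodziej's estimate depends only on this bound and on the $L^2(\bar\mu_T)$ norm of the density [DGG23, Li24]. This gives (a).

The density of $\varepsilon^{-1/2}\mathbf 1_B\lambda$ is bounded in $L^2(\bar\mu_T)$. A fixed multiple of this measure lies below a smooth volume form of mass $V$ with the same property. Yau's theorem and Kołodziej's estimate give (b).

For (c), apply (b) to $B=\{U\ge\phi+\varepsilon^{1/2}\}$, which has measure at most $\varepsilon^{1/2}$. With $s=C\varepsilon^{1/4n}$, the function $(1-s)U+s\chi-Cs$ is at most $U$, and its measure is at least $2\lambda$ on $B$. By the comparison principle it is at most $\phi+\varepsilon^{1/2}$. ∎

### 3.3. Lifting non-Archimedean metrics

For $\psi\in\mathrm{CPSH}(H)$ define
$$U_T\psi={\sup}^*\Big\{\frac{\log|f|}{mT}+\lambda:\ f\in R_m,\ |f|\le e^{m\rho}\text{ on }X,\ \frac{\log|f|}m+\lambda\le\psi\text{ on }X^{\rm na}\Big\}.$$
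This operator is monotone, commutes with constants, and satisfies $U_T\rho=\rho_T$. When $\psi$ comes from an ample test configuration, $TU_T\psi-\rho$ is its geodesic ray [RWN14]. That ray has linear energy and extends to a locally bounded metric on the test configuration [BBJ21]. By uniform approximation we obtain the following for every $\psi$.

**(L1)** $E_T(U_T\psi)=E(\psi)$.

**(L2)** $U_T\psi\to\psi$ on the hybrid space. By [PS23] and the CLN bound, also $\mathrm{MA}_T(U_T\psi)\to\mathrm{MA}(\psi)$.

**(L3)** $(U_T\psi)^\flat\le\psi+C/T$ on $S_T$.

To see (L3), cover $Z_\sigma$ by finitely many polydiscs, and sum the expansion of $f$ in $z$ using Cauchy's estimates. On $\Pi^+_{\sigma,k}$ this bounds $\log|f|$ by $Cm$ plus its NA value at $k-C(1,\dots,1)$. Now apply Lemma 2.1.

## 4. Effective hybrid comparison

**Lemma 4.1.** *Consider a family as in Corollary C, with the skeleta of nearby fibers identified. For rational points $v_1,\dots,v_s\in\mathrm{Sk}$ and real numbers $c_j$, the dimension of $W=\{f\in R_m:v_j(f)\ge c_j\text{ for all }j\}$ is locally constant.*

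*Proof.* Work étale locally on the base. Let $\pi:Y\to\bar X$ be a smooth projective toroidal modification extracting the $v_j$. Then $K_Y+D_Y\sim0$, and $W=H^0(Y,G)$ for an integral divisor $G$ supported on $D_Y$.

Choose $b$ such that $G'=b\pi^*H-G$ has positive coefficient along every component of $D_Y$. Take a general $H'\in|b\pi^*H|$. For large $l$, the divisor
$$\Delta=D_Y-G'/l+H'/l$$
is big and has coefficients in $[0,1)$. It is relatively SNC near a given fiber, and $l(K_Y+\Delta)\sim G$. For a relatively SNC klt pair with $\Delta$ big and $l\Delta$ integral, $h^0(l(K+\Delta))$ is constant on the fibers [HMX13, Theorem 1.8]. ∎

The next result says that a section which almost satisfies vanishing conditions on the skeleton is close to one that satisfies them exactly. Give $R_m$ the norm of $L^2(e^{-2m\rho}\omega_0^n)$.

**Proposition 4.2.** *Let $S$ be a finite set of rational points interior to maximal cones, and let $\tau:S\to\mathbf R$. Put $W=\{f\in R_m:\log|f|\le\tau\text{ on }S\}$. Let $\Lambda$ be the set of $(\sigma,\beta,\beta')$ such that $|\beta|+|\beta'|\le C_1m$ and $-\langle\beta,t\rangle>\tau(t)$ for some $t\in S\cap\sigma$. Then, for $C_1$ large, $m\ge2$ and $f\in R_m$,*
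$$\operatorname{dist}(f,W)\le e^{m^C}\max_\Lambda|c_{\sigma,\beta,\beta'}(f)|,$$
*with $C$ independent of $S$ and $\tau$.*

*Proof.* By Lemma 2.1, $W$ is the kernel of the coefficient map $c_\Lambda$. Let $M$ be the matrix of $c_\Lambda$ on the monomials of degree $m$ in a basis of $R_1$, and let $r$ be its rank.

The pair, this basis, the points $p_\sigma$, and the étale coordinates with their derivations are defined over a finitely generated ring
$$\mathcal A=\mathbf Z[x_1,\dots,x_N]/(Q_1,\dots,Q_q)\subset\mathbf C.$$
Let $\mathcal B\subset\mathbf C^N$ be the zero set of the $Q_i$, and let $b\in\mathcal B$ be the point given by this inclusion. After inverting an element of $\mathcal A$, the variety $\mathcal B$ is smooth and the data form a log smooth family over it. We may assume that the monomials span $R_m$ on every fiber. Lemma 2.1 holds on all fibers with one constant $C_1$.

The entries of $M$ are computed by differentiating products of $m$ fixed functions $O(m)$ times. After multiplication by $(Cm)!$, they are therefore integer polynomials in $x$ of degree and logarithmic height at most $m^C$. The same holds for the $r\times r$ minors $M_I$ of the scaled matrix, of which there are at most $e^{m^C}$.

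The rank of $M$ is locally constant on $\mathcal B$ by Lemma 4.1. Since $\mathcal A$ is a domain embedded in $\mathbf C$ by $b$, the generic rank on every component is $r$. Hence the $M_I$ and the $Q_i$ have no common zero in $\mathbf C^N$.

We apply the arithmetic Nullstellensatz [KPS01, Theorem 1]. It gives an integer $a\ne0$ and integer polynomials $g_I,g_i$ with
$$a=\sum g_IM_I+\sum g_iQ_i.$$
For fixed $N$, their degrees and logarithmic heights are bounded polynomially in those of the data and in the logarithm of the number of equations. Here all these quantities are at most $m^C$. Evaluating at $b$ gives $\max_I|M_I(b)|\ge e^{-m^C}$.

Cramer's rule now produces $f'\in R_m$ with $c_\Lambda f'=c_\Lambda f$ and $\|f'\|\le e^{m^C}\|c_\Lambda f\|_\infty$. Then $f-f'\in W$. ∎

**Proposition 4.3.** *Let $\phi\in\mathcal L_T$ satisfy $|\phi-\rho_T|\le C$. There is $\psi'\in\mathrm{CPSH}(H)$ such that*
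$$\phi\le U_T\psi'+CT^{-\gamma}\ \text{ on }X,\qquad|\phi^\flat-\psi'|\le CT^{-\gamma}\ \text{ on }S_T.$$
*Consequently $\|\phi-[\psi']_T\|_{L^1(\bar\mu_T)}\le CT^{-\gamma}$.*

*Proof.* Consider the filtration
$$W_\lambda=\{f\in R_m:m^{-1}\log|f|+\lambda\le\phi^\flat\text{ on }S_T\}.$$
Take an adapted orthonormal basis $e_j$, with jumps $\lambda_j$, and put $\psi'=\max_j(m^{-1}\log|e_j|+\lambda_j)$. Then $\psi'\le\phi^\flat$ on $S_T$.

Fix $x\in X$. Apply the Ohsawa–Takegoshi theorem with the weight $(m-m_0)T\phi+m_0\rho$, where $m_0$ is large and fixed. It gives $f\in R_m$ with
$$|f(x)|\ge e^{mT\phi(x)-CT},\qquad\int|f|^2e^{-2mT\phi}\omega_0^n\le e^{CT}.$$
By the submean inequality, $|f|\le e^{mT\phi^\flat(k/T)+CT}$ on $\mathbf T_{\sigma,k}$ for $k/T\in S_T$. Let $\Lambda$ be the index set attached to $W_\lambda$ in Proposition 4.2. Cauchy's estimates on these tori bound each coefficient indexed by $\Lambda$ by $e^{mT\lambda+CT+Cm}$.

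Write $f=\sum f_je_j$. Since $e_j\perp W_\lambda$ for $\lambda>\lambda_j$, Proposition 4.2 gives $|f_j|\le e^{mT\lambda_j+CT+m^C}$. Also $|e_j|\le e^{m\rho+Cm}$. It follows that
$$\phi(x)\le U_T\psi'(x)+C/m+m^C/T.$$
Take $m$ to be a small power of $T$. The remaining assertions follow from (L3) and Lemmas 2.1 and 3.1. ∎

**Proposition 4.4.** *Let $\nu$ and $\psi$ be as in (N1). Let $\nu_T\le C\bar\mu_T$ be smooth positive volume forms on $\bar X$ of mass $V$. Suppose*
$$\Big|\int[\xi]_T\,d\nu_T-\int\xi\,d\nu\Big|\le\varepsilon_T$$
*for all $1$-Lipschitz $\xi$ with $|\xi(0)|\le1$, where $\varepsilon_T\to0$. Then the solution $\phi_T\in\mathcal L_T$ of $\mathrm{MA}_T(\phi_T)=\nu_T$, with a suitable additive constant, satisfies*
$$\sup_X|\phi_T-U_T\psi|+\|\phi_T-[\psi]_T\|_{L^1(\bar\mu_T)}\le C(\varepsilon_T+T^{-1})^\gamma.$$

*Proof.* By Lemma 3.2(a), Proposition 4.3 applies to $\phi_T$ and gives some $\psi'$. Put $\varepsilon=\varepsilon_T+T^{-\gamma}$. The function $\phi_T$ maximizes $\mathcal F_T(\phi)=E_T(\phi)-\int\phi\,d\nu_T$. So (L1), (L3) and Proposition 4.3 give
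$$\mathcal F(\psi)-C\varepsilon\le\mathcal F_T(U_T\psi)\le\mathcal F_T(\phi_T)\le\mathcal F(\psi')+C\varepsilon.$$
By (N2), after adding one constant to both $\phi_T$ and $\psi'$, we have $|\psi'-\psi|\le C\varepsilon^\gamma$ on a large compact part of $\mathrm{Sk}$. This gives the $L^1$ estimate.

By (N1), $\psi'\le\psi+C\varepsilon^\gamma$ everywhere, so $\phi_T\le U_T\psi+C\varepsilon^\gamma$. By (L3) and the $L^1$ estimate, $\int(U_T\psi-\phi_T)\,d\nu_T\le C\varepsilon^\gamma$. Lemma 3.2(c) gives the opposite uniform bound. ∎

## 5. From non-Archimedean potentials to complete metrics

Let $u$ be as in Theorem A. Put $g=u^{1/\alpha}$, which is comparable to $\rho$, and $P_r=\mathrm{Sk}\cap\{g<r\}$.

### Outline

- Step 1: Construct an exact solution at each scale, polynomially close to one global model.
- Step 2: Estimate the difference of two nearby solutions.
- Step 3: Construct a space of harmonic functions on the skeleton.
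- Step 4: Choose a solution that stays close to the model at all smaller scales.
- Step 5: Pass to the limit and prove completeness.

### Step 1: The models

By Lemma 2.2 we may enlarge $H$ so that $\psi=P_H(u|_{\rm Sk})$ equals $u$ on $\{g\le10\}$. We may also assume $c_0g\le\rho$, where $c_0=\alpha10^{\alpha-1}$. Then $\nu=\mathrm{MA}(\psi)=F\mu^{\rm na}$, where $0\le F\le1$ has compact support and equals $1$ on $P_{10}$.

For $f\in\mathcal O(X)$, let $\deg f$ be the least $c\ge0$ with $\log|f|\le cg$ on $X^{\rm na}$. Fix a closed coordinate ball $K_0\subset X$ and define
$$\tilde g={\sup}^*\{\log^+|f|/\deg f:\ f\text{ nonconstant},\ \sup\nolimits_{K_0}|f|\le1\}.$$
The Bernstein–Walsh inequality gives $|f|\le e^{m(\rho+C)}\sup_{K_0}|f|$ for $f\in R_m$. Hence $\tilde g$ is psh and comparable to $\rho$ at infinity.

By homogeneity, $a\log|f|+\lambda\le u$ if and only if $(a\deg f)s+\lambda\le s^\alpha$ for all $s\ge0$. Moreover $f^k\in R_m$ whenever $k\deg f\le c_0m$. Comparing the definitions of $U_T\psi$ and $\tilde g$, we obtain
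$$\Theta(\tilde g/T)-C/T\le U_T\psi\le(\tilde g/T)^\alpha+C/T,\tag{5.1}$$
where $\Theta(s)$ is $s^\alpha$ continued by its tangent line beyond $s=10$. By (L2), $\tilde g/T\to g$ on the hybrid space at points with $g<10$. Rescaling $T$ extends this to all of $X^{\rm na}$.

Since $u$ is a supremum of elementary functions, $g=\sup\log^+|f|/\deg f$. By compactness of $\{g=1\}$, there are smooth functions
$$\hat g=(2m)^{-1}\log\Big(1+\sum|f_j|^2\Big)$$
whose NA counterparts approximate $g$ with any prescribed relative error. By hybrid convergence, they approximate $\tilde g$ in the same sense near infinity. Fix one with relative error $10^{-3}$.

Let $\chi_T$ be a cutoff function of $\hat g/T$, equal to $1$ below $9.5$ and to $0$ above $9.8$. Smooth $[F]_T$ to a function $F_T$ by cutting it off within distance $1/T$ of the faces of each box. Put
$$\nu_T=\big(\chi_T+c_T(1-\chi_T)F_T\big)\mu_T+T^{-1}(1-\chi_T)\omega_0^n,$$
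with $c_T$ chosen so that the mass is $V$.

Cauchy's estimates show that $(\hat g/T)^\flat$ is within $C/T$ of its NA counterpart. By Lemma 3.1, $F_T=1$ on $\operatorname{supp}\chi_T$ outside a set of $\mu_T$-measure $O(T^{-1/2})$. So $\nu_T-[F]_T\mu_T$ has total variation $O(T^{-1/2})$. The density $\nu_T/\omega_0^n$ is at least $e^{-CT}$ and has $C^2$ norm at most $e^{CT}$.

Let $\phi_T$ be the solution from Proposition 4.4. By (5.1), there is $\delta_0\in(0,1)$ such that
$$\mathrm{MA}_T(\phi_T)=\mu_T,\qquad|\phi_T-(\tilde g/T)^\alpha|\le T^{-\delta_0}\qquad\text{on }\{\hat g\le9.5T\}.\tag{5.2}$$

Since $X$ is Stein, $\tilde g/T$ is a decreasing limit of smooth psh functions. Using (5.2) and Dini's argument, choose a smooth psh function $g_T>\tilde g/T$ with $|g_T^\alpha-\phi_T|\le2T^{-\delta_0}$ on the compact set in (5.2). For $r\le9$ put
$$B_T(r)=\{g_T<r\}.$$
The CLN bound holds on these domains, by gluing with a multiple of $\tilde g/T-r$.

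We say that uniformly bounded functions $w_T$ converge *strongly* to $w$ if $\|w_T-[w]_T\|_{L^1(\nu_T)}\to0$. They converge *weakly* if $\int w_T[\xi]_T\,d\nu_T\to\int w\xi\,d\nu$ for all bounded continuous $\xi$. By Proposition 4.4, the indicator of $B_T(r)$ converges strongly to that of $P_r$. We abbreviate $\Delta_{\phi_T}$ to $\Delta_T$.

### Step 2: Differences of solutions

Suppose $\phi$ is a second smooth psh solution of $\mathrm{MA}_T(\phi)=\mu_T$, and put $w=\phi-\phi_T$. The arithmetic–geometric mean inequality gives
$$\Delta_Tw\ge0\ge\Delta_\phi w.\tag{5.3}$$

**Lemma 5.1.** *Let $I'\Subset I$ be relatively open intervals in $[0,9)$. On $\{g_T\in I\}$, let $\phi'_T$ be smooth psh solutions of $\mathrm{MA}_T=\mu_T$ with $\phi_T'-\phi_T\to0$ uniformly. Let $w_T$ be smooth and uniformly bounded, with $\Delta_{\phi'_T}w_T\ge0$. Then*
$$\limsup_T\sup_{g_T\in I'}w_T\le C(I,I')\limsup_T\int_{g_T\in I}(w_T)_+\,d\mu_T.$$

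*Proof.* Fix $x$ and put $s_0=g_T(x)$. Consider the shell $\{|g_T-s_0|\le s\}$. Let $L$ be the tangent line of $t^\alpha$ at $s_0$, and put $b=L(g_T)-\phi'_T$. Then $\Delta_{\phi'_T}b\ge-n$, $b\le o(1)$ and $b(x)=o(1)$. Since $1<\alpha\le2$, we have $b\le-cs^2+o(1)$ on the boundary of the shell.

Let $M>0$ bound $w_T$ from above on the shell, and let $N>\int(w_T)_+d\mu_T$. The part $B$ of the shell where $w_T\ge M/2$ has measure at most $2N/M$. With $\chi$ from Lemma 3.2(b), the function
$$w_T/M+b/(2cs^2)+Cs^{-2}(N/M)^{1/2n}\chi$$
is strictly subharmonic on $B$. Its maximum is therefore attained off $B$ or on the boundary. By Young's inequality,
$$w_T(x)\le\big(\tfrac12+o(1)\big)M+Cs^{-2}M(N/M)^{1/2n}\le\tfrac34M+Cs^{-4n}N.$$
Take upper limits in $T$. Then iterate over nested intervals whose gaps decrease geometrically, with ratio $\theta$ satisfying $\theta^{4n}>3/4$. ∎

**Lemma 5.2.** *If $\phi$ is a smooth psh solution on $B_T(r')$ and $|w|\le\varepsilon\le1$ there, then for $r<r'$,*
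$$\int_{B_T(r)}|\Delta_Tw|\,d\mu_T\le C(\varepsilon^2+T^{-\delta_0}).$$

*Proof.* We omit the factor $T^n$ from the integrals. Put
$$a=dd^c\phi_T,\quad b=dd^c\phi,\quad S=\sum_{j=0}^{n-2}a^jb^{n-2-j},\quad S'=\sum_{j=0}^{n-1}a^jb^{n-1-j}.$$
Let $\chi$ and $\chi_1$ be cutoff functions of $g_T$ supported in $B_T(r')$, with $\chi=1$ on $B_T(r)$ and $\chi_1=1$ on $\operatorname{supp}\chi$. For such cutoffs, $\pm dd^c\chi$ and $d\chi\wedge d^c\chi$ are at most $C\,dd^cg_T^\alpha$. By (5.3),
$$0\le dd^cw\wedge a^{n-1}\le dd^cw\wedge(a^{n-1}-b^{n-1})=-(dd^cw)^2\wedge S.$$
Integration by parts gives
$$\int\chi\,dd^cw\wedge a^{n-1}\le\int dw\wedge d^cw\wedge dd^c\chi\wedge S\le C\int\chi_1\,dw\wedge d^cw\wedge(a+dd^ce)\wedge S,$$
where $e=g_T^\alpha-\phi_T=O(T^{-\delta_0})$.

Since $dd^cw\wedge S'=0$, the term containing $a$ is at most
$$C\int\chi_1\,dd^c(w^2)\wedge S'=C\int w^2\,dd^c\chi_1\wedge S'\le C\varepsilon^2.$$
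The other term equals $C\int e\,dd^c(\chi_1\,dw\wedge d^cw)\wedge S$. The measure multiplying $e$ has bounded total variation, by Cauchy–Schwarz and the CLN bound, because $w$ is a difference of bounded psh functions. ∎

### Step 3: Harmonic functions on the skeleton

Let $G_T$ be the inverse of $\Delta_T$ on functions on $\bar X$ of $\nu_T$-mean zero. In this step, $L^1$ norms on $\bar X$ are taken with respect to $\nu_T$. The use of auxiliary Monge–Ampère equations to bound Green operators follows [GPSS24].

**Lemma 5.3.**

(a) *The operators $G_T$ are uniformly bounded on $L^\infty$ and on $L^1$.*

(b) *Let $\zeta$ be smooth of mean zero, with $|\zeta|\le1$, and let $0<\varepsilon\le1/2$. Let $w$ be the solution of mean zero of $\mathrm{MA}_T(\phi_T+w)=(1+\varepsilon\zeta)\nu_T$. Then $|w|\le C\varepsilon$ and $\|w-\varepsilon G_T\zeta\|_1\le C\varepsilon^2$.*

(c) *There is a symmetric linear operator $G$ on functions of mean zero in $L^\infty(\nu)$ with the following property. If $\zeta_T\to\zeta$ weakly, all with mean zero, then $G_T\zeta_T\to G\zeta$ strongly.*

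*Proof.* Let $\phi$ be $\phi_T$ or $\phi_T+w$. For smooth $z$ on $\bar X$ we claim
$$\Delta_\phi z\ge-1\quad\Longrightarrow\quad\sup z\le C(1+\|z\|_1).\tag{5.4}$$
Indeed, $B=\{z\ge C(1+\|z\|_1)\}$ has small measure. Lemma 3.2(b) gives $\chi$ with $\Delta_\phi\chi>n+1$ on $B$. The maximum of $z+\chi-\phi$ is then attained off $B$, which proves the claim.

Next, $\Delta_Tw\ge n((1+\varepsilon\zeta)^{1/n}-1)\ge\varepsilon\zeta-C\varepsilon^2$. Both $\Delta_Tw$ and $\zeta$ have mean zero, so
$$\|\Delta_Tw-\varepsilon\zeta\|_1\le C\varepsilon^2.\tag{5.5}$$
Let $\Lambda_T<\infty$ be the norm of $G_T$ on $L^\infty$. By symmetry its norm on $L^1$ is at most $2\Lambda_T$. Since $|w|\le C$, (5.5) gives $\|G_T\zeta\|_1\le C/\varepsilon+C\Lambda_T\varepsilon$. By (5.4), $\Lambda_T\le C/\varepsilon+C\Lambda_T\varepsilon$. Taking $\varepsilon$ small and fixed proves (a).

The $L^1$ estimate in (b) now follows from (5.5). For the uniform estimate, apply (5.4) to $w/C\varepsilon$ with $\phi_T$, and to $-w/C\varepsilon$ with $\phi_T+w$.

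For (c), we may assume by (a) that the $\zeta_T$ are smooth and bounded by $1$. Proposition 4.4 applies to $(1+\varepsilon\zeta_T)\nu_T$. For fixed $\varepsilon$, the function $w/\varepsilon$ therefore converges strongly to $(\psi_\varepsilon-\psi)/\varepsilon$. Here $\mathrm{MA}(\psi_\varepsilon)=(1+\varepsilon\zeta)\nu$, and $\psi_\varepsilon-\psi$ has mean zero. By (b), these quotients are Cauchy in $L^1(\nu)$ as $\varepsilon\to0$, and $G_T\zeta_T$ converges strongly to their limit. That limit depends only on $\zeta$. Linearity, boundedness and symmetry pass to the limit. ∎

Let $\mathcal H_0$ be the space of restrictions to $P_2$ of functions $c+G\xi$. Here $c\in\mathbf R$, and $\xi$ is continuous, of mean zero, with compact support in $\{g>2\}$. Let $\mathcal H$ be the closure of $\mathcal H_0$ in $L^1(P_2)$.

**Lemma 5.4.** *Along a sequence $T\to\infty$, let $w_T$ be smooth and uniformly bounded on $B_T(r')$, with $\|\Delta_Tw_T\|_{L^1(B_T(r'))}\to0$. For $r<r'$, a subsequence converges strongly on $B_T(r)$. If $r>2$, the restriction of the limit to $P_2$ lies in $\mathcal H$.*

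*Proof.* Use the cutoffs of Lemma 5.2. Integrating $\Delta_T(w_T^2)$ against $\chi_1$ bounds $\int\chi_1|\partial w_T|^2d\nu_T$. Hence $\chi w_T$ has bounded Dirichlet energy, and $\Delta_T(\chi w_T)$ is bounded in $L^1$.

Pass to a weak limit $w$ of $\chi w_T$. Let $\zeta_T$ be $\chi w_T-[w]_T$ minus its mean. Then $\zeta_T\to0$ weakly. By Cauchy–Schwarz for the Dirichlet form and Lemma 5.3(c),
$$\Big|\int\zeta_T\,\chi w_T\,d\nu_T\Big|\le C\Big|\int\zeta_T\,G_T\zeta_T\,d\nu_T\Big|^{1/2}\longrightarrow0.$$
So $\int\zeta_T^2\,d\nu_T\to0$, and the convergence is strong.

Now let $r>2$, and let $\zeta\in L^\infty(P_2)$ annihilate $\mathcal H_0$. Extend it by zero. It has mean zero, and by symmetry $G\zeta$ equals a constant $c$ almost everywhere on $\{g>2\}$. Choose smooth $\zeta_T\to\zeta$ of mean zero, supported in $B_T(2)$, and put $z_T=G_T\zeta_T-c$.

On $\{2<g_T<9\}$ the functions $z_T$ are harmonic and tend to zero in $L^1$. By Lemma 5.1 they tend to zero uniformly on $\operatorname{supp}\chi\setminus B_T(r)$. On $B_T(r)$ they are bounded, while $\Delta_T(\chi w_T)\to0$ in $L^1$. Therefore
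$$\int\zeta w\,d\nu=\lim\int z_T\,\Delta_T(\chi w_T)\,d\nu_T=0.$$
The Hahn–Banach theorem gives $w|_{P_2}\in\mathcal H$. ∎

### Step 4: Controlling all scales at once

Fix $\delta\in(0,\delta_0)$, to be specified below. Put $T_k=4^k$ and $B_k(r)=B_{T_k}(r)$. For a smooth psh function $\Phi$ on $X$, define
$$w_k=T_k^\delta\,(T_k^{-\alpha}\Phi-\phi_{T_k}).$$
Let $\bar w_k\in L^1(P_2)$ be the step function of box averages of $\mathbf 1_{B_k(2)}w_k$. By (5.2),
$$w_{k-1}=4^{\alpha-\delta}w_k+o(1)\quad\text{on }B_{k-1}(9),\tag{5.6}$$
with an error independent of $\Phi$. This and Lemma 5.2 are where the polynomial rate is needed.

Every $h=c+G\xi\in\mathcal H_0$ is realized by exact solutions. Let $T=T_K$. Smooth the lift of $\xi$ as in Step 1, multiply it by a cutoff in a sufficiently accurate $\hat g/T$, and correct the mean by a small multiple of that cutoff. This gives functions $\xi_T\to\xi$ of mean zero, which vanish on $B_K(2)$ and have $C^2$ norm at most $e^{CT}$. Solve
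$$\mathrm{MA}_T(\phi_T+w)=(1+T^{-\delta}\xi_T)\nu_T$$
with $w$ of mean zero, and put
$$\Phi_{K,h}=T^\alpha(\phi_T+w+T^{-\delta}c).$$
This function solves $(dd^c\Phi)^n=\mu$ on $B_K(2)$. By Lemma 5.3, its $w_K$ is bounded and converges strongly to $c+G\xi$.

**Lemma 5.5.** *The formula $(\mathcal Dh)(v)=4^{\alpha-\delta}h(v/4)$ defines a compact operator $\mathcal D:\mathcal H\to\mathcal H$.*

*Proof.* For $\Phi_{K,h}$, the function $w_{K-1}$ is bounded on $B_{K-1}(3)$ and converges to $\mathcal Dh$ over $P_2$, by (5.6). Its Laplacian tends to zero in $L^1$ on smaller domains, by Lemma 5.2. So $\mathcal Dh\in\mathcal H$ by Lemma 5.4. By density, $\mathcal D$ preserves $\mathcal H$.

Let $h_j=c_j+G\xi_j$ be bounded in $L^1(P_2)$. The functions $c_j+G_T(\xi_j)_T$ are harmonic on $B_T(2)$. Choose $T=T(j)\to\infty$ so quickly that they are within $1/j$ of $[h_j]_T$ in $L^1$, and the cube averages of $h_j$ are within $1/j$ of $h_j$. By Lemma 5.1 we may also assume that they are bounded on $B_T(3/2)$ independently of $j$. Lemma 5.4 shows that a subsequence of $h_j$ converges in $L^1(P_1)$. Hence $\mathcal D$ is compact. ∎

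Choose $\delta$ so that $\mathcal D$ has no spectrum on the unit circle. Then $\mathcal H=\mathcal H^+\oplus\mathcal H^-$, with $\mathcal H^+$ finite-dimensional. For equivalent norms and some $\lambda>1$,
$$\|\mathcal Dh^+\|\ge\lambda\|h^+\|,\qquad\|\mathcal Dh^-\|\le\lambda^{-1}\|h^-\|.$$
Extend the projection to a bounded linear map $\pi:L^1(P_2)\to\mathcal H^+$. By density there is a linear map $\iota:\mathcal H^+\to\mathcal H_0$ with $\pi\iota=\mathrm{id}$ and $\|(\iota a)^-\|\le\|a\|$.

Let $\mathbf B$ be the closed unit ball of $\mathcal H^+$. Choosing $c$, $\xi$ and $\xi_T$ linearly in $a$, we get a continuous family $\Phi_{K,\iota a}$ for $a\in\mathbf B$. Put $a_K=a$, and $a_k=\pi\bar w_k$ for $k<K$.

**Lemma 5.6.** *There are $M$ and $k_0$ with the following property. Let $k_0\le k<K$, and suppose $a_j\in\mathbf B$ for $k<j\le K$. Then*
$$|w_k|\le M\text{ on }B_k(3),\qquad\|a_k-\mathcal Da_{k+1}\|\le\lambda-1.$$

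*Proof.* Fix $M$ and $0<\eta\le1$. Suppose $\Phi$ solves the equation on $B_j(3)$ and $|w_j|\le M$ there. If $j$ is large in terms of $M$ and $\eta$, then
$$\operatorname{dist}(\bar w_j,\mathcal H)<\eta,\qquad\|\bar w_{j-1}-\mathcal D\bar w_j\|_1\le\eta,\qquad\sup_{B_{j-1}(3)}|w_{j-1}|\le C_2\|\bar w_j\|_1+\eta,\tag{5.7}$$
where $C_2$ is independent of $M$. To see this, take a sequence of counterexamples with $j\to\infty$. By Lemmas 5.2 and 5.4, a subsequence of $w_j$ converges strongly to an element of $\mathcal H$. This gives the first assertion, and (5.6) gives the second. The third follows from (5.3), (5.6) and Lemma 5.1, since $B_{j-1}(3)\subset B_j(1)$.

The same conclusions hold for $\Phi_{K,\iota a}$ at $j=K$, because there $w_K$ converges strongly to $\iota a$ over $P_2$, uniformly in $a\in\mathbf B$.

We now descend from $j=K$. We show that $\bar w_j$ is within $\eta$ of some $h_j\in\mathcal H$ with $\|h_j^-\|\le1$, starting with $h_K=\iota a$. If this holds at $j$ and $a_j\in\mathbf B$, then $\|\bar w_j\|_1\le C_3$, with $C_3$ independent of $M$. Take $M=C_2C_3+1$. By (5.7), $|w_{j-1}|\le M$ on $B_{j-1}(3)$. So $h_{j-1}$ exists, and $\|h_{j-1}-\mathcal Dh_j\|\le C\eta$. For small $\eta$ we obtain
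$$\|h^-_{j-1}\|\le\lambda^{-1}+C\eta\le1,\qquad\|a_{j-1}-\mathcal Da_j\|\le C\eta\le\lambda-1.\qquad∎$$

For $a\in\mathbf B$, let $e_k(a)$ be the radial retraction of $a_k-\mathcal Da_{k+1}$ onto the ball of radius $\lambda-1$. Define
$$x_{k_0}=0,\qquad x_{k+1}=\mathcal D^{-1}(x_k-e_k(a)).$$
All the $x_k$ lie in $\mathbf B$. By Brouwer's theorem, the map $a\mapsto x_K$ has a fixed point. At that point $a_K=x_K$. Descending with Lemma 5.6, we find that no retraction takes effect and $a_k=x_k$ for $k_0\le k\le K$.

Let $\Phi_K$ be the corresponding function. Lemma 5.6 and (5.2) give
$$(dd^c\Phi_K)^n=\mu,\qquad|\Phi_K-\tilde g^\alpha|\le C(1+\tilde g)^{\alpha-\delta}\qquad\text{on }B_{K-1}(3),\tag{5.8}$$
with $C$ independent of $K$.

### Step 5: The limit and its completeness

Add a fixed constant so that $\Phi_K\ge1$ on $B_{K-1}(3)$. Write $\Phi=\Phi_K$, $T=T_{K-1}$ and $Q=\Phi^{i\bar j}\Phi_i\Phi_{\bar j}$. We work on the compact set $\{\Phi\le T^\alpha\}\cap B_{K-1}(3)$.

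Up to scaling, $\Phi$ comes from a solution of Yau's equation on $(\bar X,\omega_0)$ with oscillation $O(T)$. The density is at least $e^{-CT}$ and has $C^2$ norm at most $e^{CT}$. Yau's Laplacian estimate therefore gives the crude bound $Q\le e^{CT}$ on our set.

Put $q(s)=(n+2)(e^{\varepsilon s}-1)/\varepsilon$, with $\varepsilon=CT^{1-\alpha}$ chosen so that $Q\le q(\Phi)$ on the boundary. We claim this holds throughout. Otherwise $\log Q-\log q(\Phi)$ has a positive interior maximum. At that point $\partial Q=bQ\,\partial\Phi$, where $b=q'/q=\varepsilon+(n+2)/q$.

Since the metric is Ricci flat, in a unitary frame we have
$$\Delta_\Phi Q=n+|\nabla^{2,0}\Phi|^2,\qquad Q_k=\Phi_{ik}\Phi_{\bar i}+\Phi_k.$$
Hence $|\nabla^{2,0}\Phi|^2\ge(bQ-1)^2$ at the maximum. Using $b'=-(n+2)b/q$, we get
$$0\ge\Delta_\Phi\big(\log Q-\log q(\Phi)\big)\ge\frac{n+1}Q+(n+2)\,b\,\Big(\frac Qq-1\Big)>0.$$
This contradiction proves the claim.

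As $\alpha>1$, we have $\varepsilon\to0$. So $Q\le(n+2+o(1))\Phi_K$ on each compact subset of $X$. By (5.8), unit geodesic balls centered in a fixed compact set stay in a fixed larger compact set. The Cheng–Yau gradient estimate, applied to the coordinates of an affine embedding, bounds $dd^c\Phi_K$ from below on compact sets. The equation then bounds it from above.

By the Evans–Krylov and Schauder estimates, a subsequence converges smoothly. Its limit $\Phi$ satisfies (5.8) on all of $X$, and
$$|\partial\Phi|^2\le(n+2)\Phi.$$
Thus $\sqrt\Phi$ is proper and Lipschitz, and the metric is complete. Hybrid convergence follows from (5.8) and $\tilde g/T\to g$.

Finally, let $B$ be the closed geodesic ball of radius $T^{\alpha/2}$ about a fixed point $o$. It lies in $\{\Phi\le CT^\alpha\}$, so $\mu_T(B)\le C$. Take $\chi$ from Lemma 3.2(b). By Laplacian comparison,
$$-T^{-\alpha}\operatorname{dist}(o,\cdot)^2+C\mu_T(B)^{1/2n}\chi$$
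is subharmonic on $B$. Comparing its values at $o$ and on $\partial B$ gives $\mu_T(B)\ge c$. So $\mu(B)\asymp T^d$. Since $2d/\alpha=2nd/(n+d)$, Theorem A is proved. ∎

## 6. From complete metrics to homogeneous potentials

Theorem A gives the implication (3)$\Rightarrow$(1) of Theorem B. We now prove the others.

### 6.1. Hybrid limits

**Proposition 6.1.** *Let $\Phi$ be a smooth psh solution of $(dd^c\Phi)^n=\mu$ with Calabi growth. Along a subsequence, $T^{-\alpha}\Phi$ converges on the hybrid space to an NA Calabi–Yau potential of Calabi growth.*

*Proof.* Write $\phi_T=T^{-\alpha}\Phi$. Given $R$, glue $\phi_T$ to $l(\rho_T-R-3)$ by a maximum, with $l$ large. The result agrees with $\phi_T$ on $\{\rho_T\le R+2\}$, and Proposition 4.3 applies to it for the divisor $lH$. Let $\psi'_T$ be the resulting metrics.

By Lemma 2.1 and a diagonal argument, $\phi_T^\flat$ converges along a subsequence to a continuous function $\tau$ on $\mathrm{Sk}$, locally uniformly on the points $k/T$. We have $\tau\asymp\rho^\alpha$. Put $u=P\tau$, fix $r$, and take $R$ and $l$ large.

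We have $\psi'_T\le\tau+o(1)$ on $\mathrm{Sk}\cap\{\rho\le R+1\}$, and $\psi'_T\le l\rho+\psi_T'(0)$ everywhere. Hence $\psi_T'\le\hat\psi+o(1)$, where $\hat\psi=P_{lH}\hat\tau$ for a suitable continuous $\hat\tau$ equal to $\tau$ on $\{\rho\le R\}$ and to $l\rho+C$ on $\{\rho\ge R+1\}$. Thus $\phi_T\le U_T\hat\psi+o(1)$ on $\{\rho_T\le R\}$. By Lemma 2.2(a), $\hat\psi\le u$ on $\{\rho\le r\}$.

For the lower bound let $\psi=P_{lH}\tau$, which equals $u$ on $\{\rho\le r\}$. Since $\alpha>1$, we have $U_T\psi\le\phi_T$ on $\{\rho_T\ge A-1\}$ for large $A$. By (L3) and Lemma 3.1, $(U_T\psi-\phi_T)_+\to0$ in $L^1(\mu_T)$. Lemma 3.2(c) gives $U_T\psi\le\phi_T+o(1)$.

By (L2), $\phi_T\to u$ over $\{\rho<r\}$, and $\phi_T-U_T\psi\to0$ uniformly there. Compactly supported smooth functions of hybrid Fubini–Study potentials are dense among test functions. Integrating by parts against them and using the CLN bound, we see that $\mathrm{MA}_T(\phi_T)$ and $\mathrm{MA}_T(U_T\psi)$ have the same limit over $\{\rho<r\}$. Hence $\mathrm{MA}(u)=\mu^{\rm na}$ on $\{\rho<r\}$, and $r$ is arbitrary. ∎

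This proves (1)$\Rightarrow$(2).

### 6.2. The transport problem

By [BL26, Theorem 1.1], $\mathcal O(X)$ has a basis $(\theta_j)$ such that
$$v\Big(\sum a_j\theta_j\Big)=\min_{a_j\ne0}v(\theta_j)\qquad\text{for all }v\in\mathrm{Sk}.$$
Put $y_j=\log|\theta_j|$, a function on $\mathrm{Sk}$. Let $\mathcal Y$ be the closure of the union of the rays through the $y_j$, for locally uniform convergence. Write $|y|=\max y/\rho$. By Lemma 2.1, the sets $\{|y|\le l\}$ are compact.

The measures $n!\,m^{-n}\sum_j\delta_{y_j/m}$ converge vaguely to a measure $\mu^\vee$ on $\mathcal Y$. Indeed, let $g$ be continuous and homogeneous of degree one, with $\{y\in\mathcal Y:y\le g\}$ nonempty. The graded linear series defined by $g+\varepsilon\rho$ contains an ample series, so the limit $\mathrm{vol}(g+\varepsilon\rho)$ exists [LM09]. Every subsequential limit therefore satisfies
$$\mu^\vee\{y\le g\}=\lim_{\varepsilon\downarrow0}\mathrm{vol}(g+\varepsilon\rho).$$
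The sets $\{y\le g\}$ are closed under intersection and generate the Borel $\sigma$-algebra, so the limit is unique. It is homogeneous of degree $n$. For positive $g$ we have $\mu^\vee\{y\le g\}=\mathrm{vol}(g)$.

For continuous $\tau$ of Calabi growth, put $\tau^*(y)=\max_{\rm Sk}(y-\tau)$.

**Lemma 6.2.** *For $\mu^\vee$-almost every $y$, this maximum is attained at a single point $x_\tau(y)$. Moreover $\mathrm{MA}(P\tau)=(x_\tau)_*\mu^\vee$.*

*Proof.* The basis $(\theta_j)$ is adapted to the filtration in (N4) for $P_{lH}\tau$, with jumps $-\tau^*(y_j/m)$. Hence
$$E(P_{lH}\tau)=-\int_{|y|\le l}\tau^*\,d\mu^\vee.$$
Replace $\tau$ by $\tau+s\xi$, with $\xi\in C_c(\mathrm{Sk})$. The one-sided derivatives of the right side at $s=0$ are the integrals of the minimum and the maximum of $\xi$ over the set of maximizers. By (N3), both equal $\int\xi\,\mathrm{MA}(P_{lH}\tau)$. Use a countable dense set of $\xi$, and let $l\to\infty$. ∎

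*Proof of (3)$\Leftrightarrow$(4).* Let $g$ be in the domain of $\mathcal M$, and put $\tau=g^\alpha$. The point $x_\tau(y)$ lies on the ray where $y/g$ is maximal, and $\alpha g(x_\tau(y))^{\alpha-1}=\max y/g$. For continuous $\xi$ homogeneous of degree zero, polar coordinates give
$$\frac d{ds}\Big|_{0}\mathrm{vol}(e^{s\xi}g)=n\int_{y\le g}\xi(x_\tau(y))\,d\mu^\vee,\qquad\frac d{ds}\Big|_0\mu^{\rm na}\{e^{s\xi}g\le1\}=-d\int_{g\le1}\xi\,d\mu^{\rm na}.$$
The measure $(x_\tau)_*\mu^\vee$ is homogeneous of degree $n(\alpha-1)=d$. So $g$ is critical exactly when this measure is a multiple of $\mu^{\rm na}$. In that case a multiple of $P\tau$ is a homogeneous NA Calabi–Yau potential, by Lemma 6.2. Conversely, every homogeneous potential has the form $P\tau$, by Lemma 2.2(c). ∎

### 6.3. A monotonicity formula

Call $\tau$ a *solution* if it is continuous, has Calabi growth and satisfies $(x_\tau)_*\mu^\vee=\mu^{\rm na}$. A solution equals $P\tau$ on $\mathrm{Sk}$, by (N3). In particular it is convex along rays. Put $\alpha'=(n+d)/d$, so that $1/\alpha+1/\alpha'=1$.

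**Proposition 6.3.** *Let $\tau\asymp\rho^\alpha$ be a solution, and put $W(s)=\mu^\vee\{y:y(x_\tau(y))\le s\}$. Then $s^{-nd/(n+d)}W(s)$ is nonincreasing and lies between two positive constants. If it is constant, then $\tau$ is homogeneous.*

*Proof.* Let $\Pi$ be the measure $(x_\tau,\mathrm{id})_*\mu^\vee$ on $\mathrm{Sk}\times\mathcal Y$. For $(x,y)$ in its support, put $s=y(x)$. Then
$$\tau(ax)+\tau^*(by)\ge abs\qquad(a,b>0),\tag{6.1}$$
with equality at $a=b=1$. In particular $\tau^*(y)\le s\le\tau^*(2y)$. So $s\asymp|y|^{\alpha'}$, which gives the two-sided bound.

Both marginals of $\Pi$ are homogeneous, so their conditional measures on rays are absolutely continuous. Hence, for $\Pi$-almost every $(x,y)$, the convex functions $\tau(ax)$ and $\tau^*(by)$ have second order expansions at $1$. Both have first derivative $s$. Write their second derivatives as $(p-1)s$ and $(q-1)s$.

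By (6.1), $(p-1)(q-1)\ge1$, that is, $1/p+1/q\le1$. We also have $1/p\ge2/\alpha-p/\alpha^2$, and likewise for $q$ and $\alpha'$. Therefore
$$p/\alpha^2+q/\alpha'^2\ge1,\tag{6.2}$$
and equality forces $p=\alpha$.

Along a ray, the function $s(a)=a\,\partial_a\tau(ax)$ increases from $0$ to $\infty$. The absolutely continuous part of $ds$ is $ps\,da/a$, and the conditional measure of $\mu^{\rm na}$ is $d\cdot a^{d-1}da$. Integrating over the rays, we obtain for $0\le\chi\in C_c(0,\infty)$
$$\int\chi(s)\,p\,d\Pi\le d\int\chi(s)W(s)\frac{ds}s.\tag{6.3}$$
The same argument on $\mathcal Y$ gives this inequality with $(q,n)$ in place of $(p,d)$. By (6.2),
$$\int\chi\,dW\le\Big(\frac d{\alpha^2}+\frac n{\alpha'^2}\Big)\int\chi W\frac{ds}s=\frac{nd}{n+d}\int\chi W\frac{ds}s.$$
This is the monotonicity.

If equality always holds, then it holds in (6.2) and (6.3). So on almost every ray $s(a)$ is absolutely continuous and $p=\alpha$. Thus $\tau(ax)=a^\alpha\tau(x)$ on almost every ray, and on every ray by continuity. ∎

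*Proof of (2)$\Rightarrow$(3).* The restriction $\tau$ of the given potential is a solution. So is each $\tau_R=R^{-\alpha}\tau(R\,\cdot)$, because $n(\alpha-1)=d$. For $R\ge1$ these functions are locally uniformly Lipschitz, by Lemmas 2.1 and 2.2.

Let $\tau_\infty$ be a subsequential limit as $R\to\infty$. Then $x_{\tau_R}(y)\to x_{\tau_\infty}(y)$ wherever the latter is unique. The slope bound in the proof of Lemma 2.2(a) shows that $y$ is bounded when $x_{\tau_R}(y)$ is. By dominated convergence, $\tau_\infty$ is a solution. It satisfies $\tau_\infty\asymp\rho^\alpha$.

Repeat the rescaling with $\tau_\infty$. Its monotone ratio has a positive limit as $s\to\infty$, so the ratio for the new limit $\tau'$ is constant. By Proposition 6.3, $\tau'$ is homogeneous, and $P\tau'$ is the required potential. ∎

This completes the proof of Theorem B.

*Proof of Corollary C.* Each space in the definition of $\mathrm{vol}(g)$ is cut out in some $R_{m'}$ by conditions at finitely many rational points of $\mathrm{Sk}$. Lemma 4.1 shows that $\mathcal M$ is the same function on nearby fibers. Apply Theorem B. ∎

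## 7. Concluding remarks

### 7.1. Examples

The potentials of [Wan25] are homogeneous. So Theorem A realizes them as hybrid limits of complete metrics for all $d<n$; in [Wan25] this was shown for $d\le2$.

The next family is not covered by [LL26]. Take $a,d\ge3$ and integers $p>q\ge1$ with $p+q=a+1$. On $\bar X=(\mathbf P^a)^d$, let $D_i$ be a general divisor of degree $p$ in the $i$-th factor, $q$ in the next, and $0$ in the others. Indices are taken modulo $d$. No $D_i$ is ample.

Forgetting one factor at a time shows that the intersections of the $D_i$ are connected. Hence $\mathrm{Sk}=\mathbf R^d_{\ge0}$. Each $\log|f|$ is a maximum of linear forms $\langle b,\cdot\rangle$ such that $\sum b_iD_i$ has a nonzero section on $Z=\bigcap D_i$. The projection of $Z$ that forgets the $i$-th factor has fibers of positive dimension, so $pb_i+qb_{i-1}\ge0$. These $d$ inequalities define a cone $\Gamma$ on which $\sum b_i\ge c|b|$.

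By Lemma 4.1, $\mathcal M$ is invariant under cyclic permutation of the coordinates. We maximize it among invariant $g$. Replacing $g$ by the supremum of its linear minorants with slope in $\Gamma$ preserves $\mathrm{vol}(g)$ and does not decrease $\mathcal M$. Averaging over the cyclic group shows that the resulting functions, normalized by $\max g/\rho=1$, are uniformly Lipschitz and at least $c\rho$. So the maximum is attained.

The differential of $\mathcal M$ at the maximizer is an invariant measure that vanishes on invariant functions. It is therefore zero. By Theorems A and B, the complement of $D$ has a complete Calabi–Yau metric with volume growth $R^{2ad/(a+1)}$.

### 7.2. Scope

The metrics of Theorem A satisfy Odaka's volume growth inequality in the form discussed in [Wan25], since $2nd/(n+d)\ge d$.

Theorem B concerns potentials of Calabi growth. Other rates do occur, for instance on a product of two Tian–Yau spaces of different dimensions, and we do not classify those metrics.

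We also make no uniqueness claim. Homogeneous transport maps between cones need not be unique, even when they are isolated [CFT26]. For this reason Theorem A is proved for every homogeneous potential, with no extremality or nondegeneracy assumption.
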